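\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newcommand\PP{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\HH{\mathcal H}
\newcommand\OO{\mathcal O}
\newcommand\dg{\rightsquigarrow}
\newcommand{\Pyr}{\operatorname{Pyr}}
\newcommand{\vol}{\operatorname{vol}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[equation]{Problem}
\newtheorem{rmk}[equation]{Remark}

\title{Nagata's problem for flats in products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Nagata type theorem for centres of arbitrary dimension in
$(\PP^1)^n$, and more generally in a product of curves. The centres are
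many very general fibres of the projections, and they may meet. We show
that the thresholds for ampleness and for bigness on the blowup agree, and
that both are given by Shearer's bound for the Lov\'asz local lemma. This
yields exact Seshadri and Waldschmidt constants for very general flats of
every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y=C_1\times\dots\times C_n$ be a product of smooth projective curves,
the main example being $(\PP^1)^n$. Write $f_i$ for the class of a fibre of
$Y\to C_i$. For $S\subset[n]=\{1,\dots,n\}$, a \emph{flat of type $S$} is a
fibre of the projection $Y\to\prod_{i\in S}C_i$. So points are flats, and
so are the lines, planes and higher dimensional subspaces parallel to the
coordinate axes.

Fix a family $\HH$ of subsets of $[n]$, each with at least two elements, and
choose $r_S$ very general flats of each type $S\in\HH$. Let $X$ be the blowup
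of $Y$ along all of them, and $E_S$ the sum of the exceptional divisors of
type $S$. We study the classes
$$L=\sum_{i=1}^n a_if_i-\sum_{S\in\HH}m_SE_S,\qquad a_i,m_S\in\RR_{>0}.$$
Put $c_S=r_Sm_S^{|S|}/|S|!$, and for $U\subset[n]$ define the matching
polynomial
$$\mu_U(a,c)=\sum_{M}(-1)^{|M|}\prod_{S\in M}c_S
\prod_{i\in U\setminus\bigcup M}a_i.$$
Here $M$ runs over all sets of pairwise disjoint members of $\HH$ contained
in $U$, including the empty set. The degree of $L$ on a general fibre of
$X\to\prod_{i\notin U}C_i$ is $|U|!\,\mu_U$. Hence $L$ can be ample only if
$(a,c)$ lies in
$$\Omega=\{(a,c)\in\RR_{>0}^n\times\RR_{>0}^{\HH}:\ \mu_U(a,c)>0
\text{ for all }U\subset[n]\}.$$

\begin{prob}[Nagata's problem for flats]\label{prob:main}
When there are many flats, is this necessary condition sufficient for
ampleness? Is it also necessary for bigness?
\end{prob}

For points and a fixed integral polarisation this is a case of the
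Nagata--Biran--Szemberg conjecture. That conjecture, together with Nagata's
original one, was recently proved by OpenAI \cite{OAI1,OAI2,OAI3}; see also
\cite{Bruce,Ito,LU,Tevelev}. Dumnicki, Harbourne, Szemberg and
Tutaj-Gasi\'nska proposed that the same phenomenon holds for centres of
positive dimension. They conjecture that the Waldschmidt constant of many
very general disjoint linear subspaces of $\PP^n$ is the largest root of the
top self-intersection polynomial \cite[Conjecture C]{DHST}, and they prove
this equality for $(n-1)^{n-2}$ lines. Problem \ref{prob:main} is the
corresponding question for $(\PP^1)^n$, with no assumption that the centres
are disjoint or have the same dimension. We answer both parts positively.

\begin{thm}\label{thm:main}
Let $B\subset\RR_{>0}^n\times\RR_{>0}^{\HH}$ be compact. There is an integer
$r_0=r_0(\HH,B)$ such that, if all $r_S\ge r_0$ and the flats are very
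general, the following are equivalent for every $L$ with $(a,c)\in B$:
\begin{enumerate}
\item $L$ is ample;
\item $L$ is big;
\item $(a,c)\in\Omega$.
\end{enumerate}
\end{thm}

When the flats all have the same dimension the answer takes the shape of
Nagata's inequality. For $2\le d\le n$ let $\lambda_{n,d}$ be the largest
real root of
$$h_{n,d}(t)=\sum_{0\le j\le n/d}
\frac{(-1)^j\,n!}{j!\,(d!)^{2j}\,(n-dj)!}\;t^{n-dj}.$$

\begin{cor}\label{cor:nagata}
Blow up $r$ very general flats of each of the $\binom nd$ types of
codimension $d$. Let $E$ be the total exceptional divisor and $H=\sum f_i$.
If $r\ge r_0(n,d)$ then
$$tH-E\text{ is nef}\iff tH-E\text{ is pseudoeffective}\iff
t\ge\lambda_{n,d}\,r^{1/d}.$$
\end{cor}

For instance, if $r$ is large, a surface of degree $(t,t,t)$ in $(\PP^1)^3$
with multiplicity $m$ along $r$ very general lines in each direction has
$t\ge m\sqrt{3r/2}$, and the constant is sharp.

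A flat of codimension $d$ in $(\PP^1)^n$ is cut out by $d$ linear forms in
the $2n$ homogeneous coordinates. These forms also define a linear subspace
of $\PP^{2n-1}$, so we obtain a statement about symbolic powers.

\begin{cor}\label{cor:wald}
Let $Y=(\PP^1)^n$, and let $I$ be the ideal of the $r\binom nd$ linear
subspaces of $\PP^{2n-1}$ given by the flats of Corollary \ref{cor:nagata}.
For $r\ge r_0(n,d)$ the Waldschmidt constant of $I$ is
$n\lambda_{n,d}\,r^{1/d}$.
\end{cor}

\begin{rmk}
Put $p_S=c_S/\prod_{i\in S}a_i$. In these coordinates $\Omega$ is Shearer's
region \cite{Shearer,SS} for events of probability $p_S$, where two events
are dependent when their types meet. The same region governs the common
kernel of local linear conditions on a tensor product. This is the quantum
local lemma of \cite{SMLM}, which He--Li--Sun--Zhang \cite{HLSZ} proved to
be sharp for generic conditions. Their theorem does not apply here: vanishing
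conditions along flats depend on a fixed number of parameters, however large
the degrees become. Theorem \ref{thm:main} says that these conditions have
the generic threshold all the same.
\end{rmk}

The main work is to show that $L$ is not big outside $\Omega$. We degenerate
one factor at a time to two lines meeting in a node, and share out the degree
and the flats between the components. The shares are chosen by the recursion
for the matching polynomial, as in the inductions of \cite{HL,HLSZ}. (Nodal
degenerations of the factors were used to bound ample cones of products in
\cite{CK,Ross}. Our splitting step is a form of Dumnicki's diagram cutting
\cite{Dumnicki}.) This leaves a problem about points in $(\PP^1)^d$, with a
polarisation that is real and varies with $L$. The explicit thresholds of
\cite{Ito,LU} grow with the denominators of the polarisation, so we need a
uniform statement, which is Proposition \ref{prop:box}. We obtain it by
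extending OpenAI's degenerations from simplices to boxes with real sides.
Ampleness then follows from a criterion of de
Fernex--K\"uronya--Lazarsfeld \cite{dFKL}.

\begin{rmk}
The argument uses the product structure throughout. It does not prove the
conjecture of \cite{DHST} for very general subspaces of $\PP^n$; the
subspaces in Corollary \ref{cor:wald} are in special position.
\end{rmk}

\noindent{\bf Notation and conventions:} The ground field is $\CC$, and
divisor classes are numerical classes with real coefficients. A configuration
is very general if it avoids a countable union of proper closed subsets of
its parameter space. We write $\HH|_U$ for the set of members of $\HH$
contained in $U$. We call $\HH$ connected if, for every nonempty
$U\subsetneq[n]$, some member meets both $U$ and its complement. The closure
and boundary of $\Omega$ are taken inside the open orthant. Finally,
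$\Delta(a_1,\dots,a_d)$ is the simplex with vertices
$0,a_1e_1,\dots,a_de_d$.

\section{Preliminaries}

\subsection{Divisors on the blowup}

Two general flats are disjoint if their types meet, and flats with pairwise
disjoint types meet transversally. So $\pi\colon X\to Y$ is the fibre product
of the blowups of the single flats, and $X$ is smooth. The class
$N\sum f_i-\sum E_S$ is ample for $N\gg0$. A flat $Z$ of type $S$ has trivial
normal bundle and class $\prod_{i\in S}f_i$. Therefore
$$\pi_*e^{L}=e^{\sum a_if_i}\prod_{S\in\HH}
\Big(1-\frac{m_S^{|S|}}{|S|!}\prod_{i\in S}f_i\Big)^{r_S},$$
and since $f_i^2=0$ we get
\begin{equation}\label{eq:degree}
L^n=n!\,\mu_{[n]}(a,c).
\end{equation}

If $E_Z$ is the exceptional divisor over $Z$, then
\begin{equation}\label{eq:oneflat}
\sum_{i\in S}f_i-E_Z\quad\text{is nef.}
\end{equation}
Indeed this class is pulled back from the blowup of $\prod_{i\in S}C_i$ at a
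point, and an irreducible curve through that point meets one of the
coordinate fibres through it properly.

We use the following criterion for ampleness.

\begin{thm}[de Fernex--K\"uronya--Lazarsfeld {\cite[Theorem A]{dFKL}}]
\label{thm:dfkl}
Let $D$ be a $\mathbb Q$-divisor and $A$ a very ample divisor on a smooth
projective variety of dimension $n$. Suppose that for all small rational
$t\ge0$ and all $i>0$ one has $h^i(k(D-tA))=o(k^n)$, where $k$ runs over
sufficiently divisible integers. Then $D$ is ample.
\end{thm}

\subsection{The matching polynomial}

Sorting the sets $M$ by the member that contains a given $v\in U$ gives
\begin{equation}\label{eq:rec}
\mu_U=a_v\,\mu_{U\setminus v}-\sum_{v\in S\in\HH|_U}c_S\,\mu_{U\setminus S},
\qquad \mu_\emptyset=1.
\end{equation}
The next lemma is standard in the theory of Shearer's region; compare
\cite{SS}.

\begin{lem}\label{lem:omega}
Let $(a,c)\in\overline\Omega$.
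\begin{enumerate}
\item For $v\in U$ we have $0\le\mu_U\le a_v\mu_{U\setminus v}$. In
particular $\mu_{[n]}=0$ on $\partial\Omega$.
\item If $\HH$ is connected then $\mu_U>0$ for every $U\ne[n]$.
\end{enumerate}
\end{lem}

\begin{proof}
All the $\mu_U$ are nonnegative, so (1) follows from \eqref{eq:rec}. For (2),
let $U$ be minimal with $\mu_U=0$, and suppose $U\neq[n]$. Choose $S\in\HH$
that meets $U$ and contains some $v\notin U$, and put $U'=U\cup S$. By (1),
$\mu_{U'}=\mu_{U'\setminus v}=0$. Then \eqref{eq:rec} forces
$\mu_{U'\setminus S}=0$. But $U'\setminus S$ is a proper subset of $U$.
\end{proof}

\subsection{Degenerations of polytopes}

Let $V$ be a finite dimensional space of holomorphic functions on a connected
complex manifold. We say that $V$ is \emph{$(r,\nu)$-empty} if there are $r$
points such that no nonzero element of $V$ has multiplicity $>\nu$ at all of
them. This says that a matrix of jets is injective. If one tuple of points
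has this property, then so does every tuple outside a proper analytic subset.

Emptiness passes to subspaces. It is unaffected by shrinking the manifold or
changing coordinates. It is also an open condition: if a basis of $V_t$
converges locally uniformly to a basis of an $(r,\nu)$-empty space as
$t\to0$, then $V_t$ is $(r,\nu)$-empty for small $t$.

For a convex polytope $P\subset\RR^d$ with real vertices, let $V(P)$ be the
span of the Laurent monomials with exponents in $P$. We write $P\dg Q$ if $P$
and $Q$ have the same volume and the following holds. For all $r$ and $\nu$,
all real $\kappa_1,\dots,\kappa_l\ge0$, and all distinct Laurent monomials
$M_1,\dots,M_l$ in any number of further variables,
$$\bigoplus_i V(\kappa_iQ)M_i\ \text{ is $(r,\nu)$-empty}
\quad\Longrightarrow\quad
\bigoplus_i V(\kappa_iP)M_i\ \text{ is $(r,\nu)$-empty.}$$
This relation is transitive, and $P\dg gP$ for $g\in GL_d(\ZZ)$. The further
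variables let us work slice by slice. Thus $P\dg Q$ implies
$P\times R\dg Q\times R$ for any polytope $R$, and also
$\Pyr_hP\dg\Pyr_hQ$, where
$$\Pyr_hP=\{(t,x):0\le t\le h,\ x\in(1-t/h)P\}.$$
Note that $\Pyr_h\Delta(a_1,\dots,a_d)=\Delta(h,a_1,\dots,a_d)$.

The first operation is the compression of \cite{OAI2,OAI3} (see
\cite[\S4]{Ito}), applied twice.

\begin{lem}\label{lem:compress}
Let $P\subset\RR^2\times\RR^{d-2}$ have planar slices $P_z$, and let
$v\in\ZZ^2$ be primitive. For $t\ge0$ with $P_z\cap(P_z-tv)\neq\emptyset$,
let $w(t,z)$ be the length of the image of this set under $\det(v,\cdot)$.
Then
$$P\dg P^v:=\{(t,s,z):0\le s\le w(t,z)\}.$$
If $P\subset\RR^2$ is a triangle, or a quadrilateral with a diagonal parallel
to $v$, then $P^v=\Delta(\ell,w)$. Here $\ell v$ is the longest chord of $P$
parallel to $v$, and $w$ is the length of $\det(v,P)$.
\end{lem}

\begin{proof}
The Laurent polynomials in one variable with exponents in an interval of
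length $\ell$ have a basis of elements $x^e(x-1)^i$, with $e$ fixed and
$0\le i\le\ell$. Put $x=1+\delta\zeta$, divide by $\delta^i$, and let
$\delta\to0$. The basis converges to the monomials $\zeta^i$. Hence
$P\dg P'$, where $P'$ is obtained by sliding every chord parallel to a given
axis until it starts on the corresponding coordinate hyperplane.

Choose lattice coordinates in which $v=e_1$ and $\det(v,\cdot)$ is the second
coordinate. Sliding along the first axis and then along the second gives
$P^v$. In the two planar cases the chord length is linear on each side of the
longest chord, so that $w(t)=w(1-t/\ell)$.
\end{proof}

The second operation introduces a real parameter. It applies to the
trapezoids
$$T(A,B,\sigma)=\{(u_1,u_2):0\le u_1\le A,\ 0\le u_2\le B-\sigma u_1\},
\qquad 0<\sigma A\le B.$$
The method is to pass to the normal cone of a curve and then let the curve
acquire a node. It is due to OpenAI \cite{OAI1}, and was developed further in
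\cite{Tevelev,Bruce}. The estimate at the node is the one in
\cite{OAI2,OAI3}; see \cite[Proposition 1.8]{LU}.

\begin{lem}\label{lem:shear}
Let $T=T(A,B,\sigma)$, and let $p\ge3$ be odd with $\sigma p\ge2$. Put
$h=A/p$, $W=pB$ and $\gamma=\sigma p^2$. For every $\tau\in[0,1]$,
$$T\dg T_\tau:=\{(s,t):0\le t\le h,\
-(1-\tau)(W-\gamma t)\le s\le\tau(W-\gamma t)\}.$$
\end{lem}

\begin{proof}
Both polygons have area $AB-\sigma A^2/2$. Fix the numbers $\kappa_i$. If
$\tau'$ is close enough to $\tau$, every lattice point of $\kappa_iT_{\tau'}$
lies in $\kappa_iT_\tau$. So we may assume that $\tau$ is irrational. The
changes of coordinates below do not depend on $i$, so we describe them for
one $\kappa$ and omit the monomials $M_i$.

Let $g=y^2-x^2-x^p$. Near the origin $g=\xi\eta$, in the local coordinates
$\xi,\eta=y\mp x\sqrt{1+x^{p-2}}$. Each curve $D_q=\{g=q\}$ is irreducible.
It has one place at infinity, where $x$ and $y$ have poles of orders $2$ and
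$p$. Let $\Lambda_\omega$ be the span of the monomials $x^{u_1}y^{u_2}$ with
$u_1\ge0$, $u_2\in\{0,1\}$ and $2u_1+pu_2\le\omega$.

\smallskip\noindent\emph{Step 1.}
Fix a small $q>0$. Write a nonzero $F\in V(\kappa T)$ as $(g-q)^jF_0$, where
$F_0$ does not vanish on $D_q$. Comparing degrees in $x$ gives
$j\le\kappa h$. For the weights $(\sigma,1)$ the polynomial $g-q$ has degree
$\sigma p$. So the exponents of $F_0$ satisfy
$$2u_1+pu_2\le p(\sigma u_1+u_2)\le p(\kappa B-\sigma pj)=\kappa W-\gamma j.$$
Thus $F_0$ agrees on $D_q$ with an element of $\Lambda_{\kappa W-\gamma j}$.

The part of $D_q$ in a fixed small bidisc about the origin is an annulus
$\mathcal A_q$, and $\xi$ and $z=g-q$ are coordinates near it. Take a basis
of $V(\kappa T)$ adapted to the filtration by $j$, and rescale $z$. In the
limit we get linearly independent elements of
\begin{equation}\label{eq:graded}
\bigoplus_{0\le j\le\kappa h}
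\Lambda_{\kappa W-\gamma j}\big|_{\mathcal A_q}\cdot z^j.
\end{equation}
So it is enough to prove that \eqref{eq:graded} is empty for one small $q$.

\smallskip\noindent\emph{Step 2.}
Parametrise $\mathcal A_q$ by $\xi=q^{1-\tau}\zeta$ and
$\eta=q^\tau\zeta^{-1}$. We claim that, as $q\to0$, a basis of
$\Lambda_\omega|_{\mathcal A_q}$ converges to distinct monomials $\zeta^s$
with
\begin{equation}\label{eq:range}
-(1-\tau)\omega\le s\le\tau\omega.
\end{equation}
Then \eqref{eq:graded} converges to a subspace of $V(\kappa T_\tau)$, which
proves the lemma.

Give $\xi$ and $\eta$ the weights $1-\tau$ and $\tau$, so that $g$ has weight
$1$. As $\tau$ is irrational, a nonzero polynomial $G$ has a unique term
$\xi^{u_1}\eta^{u_2}$ of least weight at the origin. Call this weight
$\theta(G)$, and put $s(G)=u_1-u_2$. On $\mathcal A_q$ the function
$q^{-\theta(G)}G$ converges to a nonzero multiple of $\zeta^{s(G)}$, locally
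uniformly on $\CC^*$.

Now let $G\in\bigoplus_{i\ge0}g^i\Lambda_\omega$, and suppose first that
$g\nmid G$. Let $\alpha$ and $\beta$ be the orders of $G$ along the branches
$\eta=0$ and $\xi=0$ of $D_0$. The only pole of $G$ on the normalisation of
$D_0$ has order at most $\omega$, so $\alpha+\beta\le\omega$. Both
$\xi^\alpha$ and $\eta^\beta$ occur in $G$. Hence
$$\theta(G)\le\min\{(1-\tau)\alpha,\tau\beta\}\le\tau(1-\tau)\omega.$$
It follows that $u_1\le\tau\omega$ and $u_2\le(1-\tau)\omega$, so $s(G)$
satisfies \eqref{eq:range}. Multiplying by $g$ raises $\theta$ by $1$ and
leaves $s$ unchanged. Thus \eqref{eq:range} holds for every nonzero $G$.

The space $\bigoplus_{i\le N}g^i\Lambda_\omega$ has
$(N+1)\dim\Lambda_\omega$ distinct least monomials, all of weight at most
$N+\omega$. At most $N+\omega+1$ of them have a given value of $s$. Letting
$N\to\infty$, we see that $s$ takes at least $\dim\Lambda_\omega$ values.
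Choose $\dim\Lambda_\omega$ elements $G$ with distinct values of $s$. Since
$g=q$ on $\mathcal A_q$, their restrictions lie in
$\Lambda_\omega|_{\mathcal A_q}$. Their normalised limits are linearly
independent, so for small $q$ they form the required basis.
\end{proof}

Part (2) of the next lemma is from \cite{OAI3}; see \cite[Proposition
8.1]{Ito}, which has a better constant.

\begin{lem}\label{lem:simplex}\
\begin{enumerate}
\item With $T$ and $p$ as in Lemma \ref{lem:shear}, we have
$T\dg\Delta\big(A/p,\ p(2B-\sigma A)\big)$.
\item If $d\ge2$ and $0<\epsilon\le\frac16\min a_i$, then
$\Delta(a_1,\dots,a_d)\dg
\Delta(\epsilon,\dots,\epsilon,\ a_1\cdots a_d/\epsilon^{d-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $\gamma\ge2p>1$.

(1) The segment from the lower left corner of $T_\tau$ to its upper right
corner is the vector $h\cdot(W/h-\tau\gamma,\,1)$. Choose $\tau$ so that
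$N=W/h-\tau\gamma$ is an integer. Lemma \ref{lem:compress} with $v=(N,1)$
gives a triangle $\Delta(h,w)$, and $w$ is determined by the area.

(2) Let $d=2$, and write the triangle as $\Delta(A,B)=T(A,B,B/A)$ with
$A\le B$. Take $p=3$. Then $W=\gamma h$, and $T_\tau$ is the triangle with
vertices $(-(1-\tau)W,0)$, $(\tau W,0)$ and $(0,h)$. For $v=(N,1)$ with
$N\ge\gamma$, its width is $w=\tau W+Nh$. As $\tau$ and $N$ vary, $w$ takes
every value $\ge2W=6B$. In particular we can arrange $w=AB/\epsilon$, and
Lemma \ref{lem:compress} gives the result. For larger $d$, view the simplex
as an iterated pyramid over a coordinate triangle. Apply the planar case to
the $i$-th and last axes for $i=1,\dots,d-1$. The last side only grows in
this process.
\end{proof}

\section{Proofs}

We start with points. The next lemma is used to merge a simplex and an
interval into one simplex. For $b>0$ and $s\ge0$ put
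$$P_s(a_1,\dots,a_j)=\Big\{(x,u):x\in\Delta(a_1,\dots,a_j),\
0\le u\le b+sb\Big(1-\sum_i\frac{x_i}{a_i}\Big)\Big\}.$$

\begin{lem}\label{lem:merge}
If $j\ge2$ and $N=b/a_1$ is an integer, then
$$P_s(a_1,\dots,a_j)\dg\Pyr_{a_1}P_{s+1}(a_2,\dots,a_j).$$
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:compress} in the $(x_1,u)$-plane with $v=(1,N)$. Fix
$z=(x_2,\dots,x_j)$, and put $\rho=a_1(1-\sum_{i\ge2}x_i/a_i)$. The set
$P_z\cap(P_z-tv)$ is given by
$$0\le x_1\le\rho-t,\qquad 0\le u\le b-Nt+sN(\rho-t-x_1).$$
Since $N\rho\le b$, it is nonempty exactly when $t\le\rho$. Its image under
$u-Nx_1$ then has length
$$b-Nt+(s+1)N(\rho-t)
=b\Big(1-\frac t{a_1}\Big)
+(s+1)b\Big(1-\frac t{a_1}-\sum_{i\ge2}\frac{x_i}{a_i}\Big).$$
These inequalities describe the stated pyramid.
\end{proof}

\begin{prop}\label{prop:box}
Let $d\ge2$, and let $(b_1,\dots,b_d)$ range over a compact subset of
$\RR^d_{>0}$. There is an $r_0$ with the following property. If $r\ge r_0$
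and $rm^d=d!\,b_1\cdots b_d$, then for every $k\ge1$ the space of polynomials
with $\deg_{x_i}\le kb_i$ for all $i$ is $(r,km)$-empty.
\end{prop}

\begin{proof}
We show by induction on $j\ge2$ that
$$[0,b_1]\times\dots\times[0,b_j]\dg\Delta(a_1,\dots,a_j),$$
where the $a_i$ stay in a compact subset of $\RR_{>0}$.

For $j=2$ we may assume $b_1\le b_2$. Lemma \ref{lem:compress} with $v=(1,1)$
takes the rectangle to $T(b_1,b_1+b_2,2)$. Now apply Lemma
\ref{lem:simplex}(1) with $p=3$.

For the inductive step put $b=b_{j+1}$ and $\epsilon=b/N$, where $N$ is a
fixed large integer. By Lemma \ref{lem:simplex}(2) and then Lemma
\ref{lem:merge}, used $j-1$ times,
$$\Delta(a_1,\dots,a_j)\times[0,b]\dg P_0(\epsilon,\dots,\epsilon,a)
\dg(\Pyr_\epsilon)^{j-1}P_{j-1}(a),$$
where $a=a_1\cdots a_j/\epsilon^{j-1}$. The polygon $P_{j-1}(a)$ is the
trapezoid $T(a,jb,(j-1)b/a)$. Its slope is bounded below, so Lemma
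\ref{lem:simplex}(1) applies with a fixed $p$. This turns the iterated
pyramid into a simplex, whose sides again stay in a compact subset of
$\RR_{>0}$.

Now take $j=d$. For large $r$ we have $m\le\frac16\min a_i$. Volumes are
preserved, so Lemma \ref{lem:simplex}(2) takes the box to
$\Delta(m,\dots,m,rm)$. Suppose $F\in V(k\Delta(m,\dots,m,rm))$ has
multiplicity $>km$ at $r$ distinct points of the last coordinate axis.
Consider the coefficient in $F$ of a monomial of degree $e$ in
$x_1,\dots,x_{d-1}$. It is a polynomial in $x_d$ of degree at most $r(km-e)$,
and it has $r$ zeros of order $>km-e$. Hence it vanishes, and $F=0$.
\end{proof}

We turn to flats. Suppose numbers $r_S$ and $m_S$ are given for $S\in\HH$.
For $a\in\RR^n_{>0}$ and $\HH'\subset\HH$, we call the pair $(a,\HH')$
\emph{empty} if the following holds for every $k\ge1$. For a general choice
of $r_S$ flats in $\CC^n$ of each type $S\in\HH'$, no nonzero polynomial with
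$\deg_{x_i}\le ka_i$ has multiplicity $>km_S$ along every chosen flat of
type $S$, for all $S\in\HH'$.

By semicontinuity it is enough to find one such choice for each $k$.
Emptiness persists when $a$ is decreased or $\HH'$ is enlarged. If all
members of $\HH'$ lie in $U$, it is enough to check emptiness in the
variables indexed by $U$, since we can expand in the other variables.

\begin{lem}\label{lem:split}
Suppose that $a,a',a''$ agree outside the $u$-th entry, and that
$a_u=a_u'+a_u''$. Suppose that $(a',\HH')$ and $(a'',\HH'')$ are empty, and
that no member of $\HH'\cap\HH''$ contains $u$. Then $(a,\HH'\cup\HH'')$ is
empty.
\end{lem}

\begin{proof}
We degenerate the $u$-th line to two lines, with coordinates $x_u/t^2$ and
$x_u$. Fix $k$ and a general configuration of flats for $\HH'\cup\HH''$. For
$t\neq0$, multiply by $t^2$ the $u$-th coordinate of each flat whose type
lies in $\HH'$ and contains $u$. Suppose that for every $t$ there is a
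nonzero polynomial $F_t$ with the given degrees and multiplicities.

Put $e=\lfloor ka'_u\rfloor+1$. Showing only the variable $x_u$, write
$$F_t(x_u)=t^{2e-1}F'_t(x_u/t^2)+x_u^eF''_t(x_u),$$
with $\deg_{x_u}F'_t\le e-1\le ka_u'$ and $\deg_{x_u}F''_t\le ka''_u$. Scale
the pair $(F'_t,F''_t)$ to have norm one, and let $(F',F'')\ne0$ be a limit
as $t\to0$. Then
$$F_t\to x_u^eF''\qquad\text{and}\qquad t^{1-2e}F_t(t^2x_u)\to F'.$$
Flats whose type does not contain $u$ are invariant under scaling $x_u$. So
$F'$ has the required multiplicities along the original flats for $\HH'$. The
flats for $\HH''$ have not moved, and none lies in $\{x_u=0\}$. So $F''$ has
the required multiplicities along them. Hence $F'=F''=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:empty}
Let $B\subset\RR_{>0}^n\times\RR_{>0}^\HH$ be compact. There is an $r_0$ such
that $(a,\HH)$ is empty whenever all $r_S\ge r_0$ and
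$(a,c)\in B\setminus\Omega$.
\end{prop}

\begin{proof}
We use induction on $n$. If $n=1$ then $\HH=\emptyset$, and $\Omega$ is the
whole orthant. If $\HH$ is disconnected then each $\mu_U$ factors over the
two parts of $[n]$, and the inductive hypothesis applies to one of the parts.
So assume that $\HH$ is connected.

The point $(ta,c)$ lies in $\Omega$ for all large $t$, uniformly on $B$.
Replacing $a$ by $ta$ for a suitable $t\ge1$, we may assume that $B$ is a
compact subset of $\partial\Omega$. By Lemma \ref{lem:omega}, on $B$ we have
$\mu_{[n]}=0$ and $\mu_U>0$ for $U\ne[n]$.

Let $S=\{i_1,\dots,i_d\}\in\HH$ with $i_1=1$. Put
$U_l=[n]\setminus\{i_1,\dots,i_l\}$ and
$$b_1=b_1^S=\frac{c_S\,\mu_{U_d}}{\mu_{U_1}},\qquad
b_l=\frac{\mu_{U_{l-1}}}{\mu_{U_l}}\quad(2\le l\le d).$$
These are positive continuous functions on $B$. The product telescopes, and
\eqref{eq:rec} with $\mu_{[n]}=0$ evaluates the sum:
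\begin{equation}\label{eq:shares}
b_1\cdots b_d=c_S,\qquad\qquad\sum_{1\in S\in\HH}b_1^S=a_1.
\end{equation}
Let $a^{(l)}$ be obtained from $a$ by replacing $a_{i_1},\dots,a_{i_l}$ with
$b_1,\dots,b_l$, and put $\HH_l=\{S\}\cup\HH|_{U_l}$.

\smallskip\noindent\emph{Claim: If $r_0$ is large, then $(a^{(l)},\HH_l)$ is
empty for $l=d,d-1,\dots,1$.}\smallskip

For $l=d$ this is Proposition \ref{prop:box} in the variables indexed by $S$,
because $r_Sm_S^d=d!\,c_S=d!\,b_1\cdots b_d$.

Assume the claim for some $l\ge2$, and put $u=i_l$. By \eqref{eq:rec},
$$a_u-b_l=\frac1{\mu_{U_l}}\sum_{u\in R\in\HH|_{U_{l-1}}}
c_R\,\mu_{U_{l-1}\setminus R}.$$
If this sum has no terms, then $a^{(l-1)}=a^{(l)}$ and $\HH_{l-1}=\HH_l$.
Otherwise $a_u-b_l$ is a positive continuous function on $B$. Let $a'$ be
obtained from $a^{(l-1)}$ by replacing $a_u$ with $a_u-b_l$. Then
$$\mu_{U_{l-1}}(a',c)=\mu_{U_{l-1}}(a,c)-b_l\,\mu_{U_l}(a,c)=0.$$
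The points $(a',c)$ form a compact set, and $|U_{l-1}|<n$. So
$(a',\HH|_{U_{l-1}})$ is empty by the induction on $n$. The only member of
$\HH_l$ that contains $u$ is $S$, and $S\not\subset U_{l-1}$. So Lemma
\ref{lem:split} applies to $(a',\HH|_{U_{l-1}})$ and $(a^{(l)},\HH_l)$. It
shows that $(a^{(l-1)},\HH_{l-1})$ is empty, which proves the claim.

The case $l=1$ says that, for each $S\in\HH$ containing $1$, the pair
$$\big((b_1^S,a_2,\dots,a_n),\ \{S\}\cup\HH|_{[n]\setminus1}\big)$$
is empty. Combine these pairs by Lemma \ref{lem:split} with $u=1$. By
\eqref{eq:shares} the result is $(a,\HH)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (1) implies (2).

\smallskip\noindent\emph{(2) implies (3).}
Fix points $q_i\in C_i$. For each choice of integers $d_i$ and $e_S$,
consider the sections of $\boxtimes\OO(d_iq_i)$ with multiplicity at least
$e_S$ along the flats of type $S$. As the flats are very general, each of
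these countably many spaces has the least possible dimension.

Suppose $L$ is big. Then so is a nearby rational class with smaller $a_i$ and
larger $m_S$. So for some $k$ one of the above spaces is nonzero, with
$d_i\le ka_i$ and $e_S>km_S$. It is then nonzero for every configuration of
flats.

The space $H^0(C_i,\OO(d_iq_i))$ has a basis of sections with distinct
vanishing orders at $q_i$, all at most $d_i$. When we rescale a local
coordinate $x_i$ at $q_i$, this basis converges, after normalisation, to
distinct monomials of degree at most $d_i$. Take any configuration of flats
in the rescaled coordinates and pass to the limit. We obtain a nonzero
polynomial with $\deg_{x_i}\le ka_i$ and multiplicities $>km_S$. So $(a,\HH)$
is not empty, and Proposition \ref{prop:empty} gives $(a,c)\in\Omega$.

\smallskip\noindent\emph{(3) implies (1).}
We use induction on $n$. The case $n=1$ is trivial. If $\HH$ is disconnected,
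then $X$ is a product and the inductive hypothesis applies to its factors. So
assume that $\HH$ is connected.

Let $B'$ be a compact neighbourhood of $B$ in the open orthant. Let
$\mathcal U$ be the set of classes $L$ with
$(a,c)\in\Omega\cap\operatorname{int}B'$. It is open in the span of the $f_i$
and $E_S$, and this span contains a very ample class. We show that every
class in $\mathcal U$ is ample.

Let $X'$ be the blowup of $C_1\times\dots\times C_{n-1}$ along the flats
whose types lie in $[n-1]$. It is the general fibre of $\phi\colon X\to C_n$,
and there is a natural map $X\to X'$. Let $L'$ be the restriction of $L$ to
$X'$. By Lemma \ref{lem:omega}(2), the $\mu_U$ with $U\subset[n-1]$ are
bounded away from zero on $\overline\Omega\cap B'$. So by induction there is
a $\delta>0$, depending only on $\HH$ and $B'$, such that for large $r_0$ the
class $L'-\delta\sum_{i<n}f_i$ is ample for all $L\in\mathcal U$. Increasing
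$r_0$, we may also assume that all $m_S\le\delta$.

A fibre of $Y\to C_n$ contains at most one of the flats. On the corresponding
fibre of $\phi$, the class $L$ agrees either with the pullback of $L'$ or
with this pullback minus a single term $m_SE_Z$. By \eqref{eq:oneflat}, $L$
is nef on every fibre. Since $\mathcal U$ is open, every $L\in\mathcal U$ is
therefore $\phi$-ample. The base of $\phi$ is a curve, so for rational $L$
and large divisible $k$,
\begin{equation}\label{eq:higher}
H^i(X,kL)=0\qquad(i\ge2).
\end{equation}

Next put $s_0=\mu_{[n]}/\mu_{[n-1]}$. Choose $S\in\HH$ containing $n$. By
\eqref{eq:rec} and Lemma \ref{lem:omega}(1),
$$a_n\ \ge\ a_n-s_0\ \ge\ \frac{c_S\,\mu_{[n]\setminus S}}{\mu_{[n-1]}}
\ \ge\ \frac{c_S}{\prod_{i\in S\setminus n}a_i}.$$
So the parameters of $L-s_0f_n$ lie in a fixed compact subset of the open
orthant. They are not in $\Omega$, because $\mu_{[n]}$ vanishes there. By the
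implication already proved, $L-s_0f_n$ is not big once $r_0$ is large.

Let $L$ and $s>s_0$ be rational. Restricting to $ks$ general fibres of $\phi$
gives
$$h^0(X,kL)\le h^0\big(X,k(L-sf_n)\big)+ks\,h^0(X',kL').$$
The first term on the right is $o(k^n)$. Letting $k\to\infty$ and then
$s\to s_0$, and using \eqref{eq:degree} on $X'$ and on $X$, we find
$$\vol(L)\le n\,s_0\,(L')^{n-1}=n!\,\mu_{[n]}=L^n.$$
By \eqref{eq:higher} and Riemann--Roch,
$h^1(kL)=h^0(kL)-\chi(kL)=o(k^n)$.

Thus all higher cohomology is $o(k^n)$ for every rational class in the open
set $\mathcal U$. By Theorem \ref{thm:dfkl} these classes are ample. (The
same use of this criterion appears, for one point, in \cite{Fujita}.) Every
class in $\mathcal U$ is a convex combination of rational ones, so it is
ample too.
\end{proof}

\section{Application to flats of a fixed dimension}

Now let $\HH$ consist of all $d$-element subsets of $[n]$, and let every
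$r_S$ equal $r$.

\begin{proof}[Proof of Corollary \ref{cor:nagata}]
The class $L_t=tH-r^{-1/d}E$ has $a_i=t$ and $c_S=1/d!$, whatever the value
of $r$. There are $n!/\big(j!\,(d!)^j(n-dj)!\big)$ sets of $j$ pairwise
disjoint members of $\HH$. So $\mu_{[n]}=h_{n,d}(t)$.

The parameters of $L_t$ lie in $\Omega$ for large $t$. They do not for small
$t$, since $\mu_S=t^d-1/d!$. Let $t_0>0$ be the largest value for which they
do not. Then $h_{n,d}>0$ on $(t_0,\infty)$, and $h_{n,d}(t_0)=0$ by Lemma
\ref{lem:omega}(1). Hence $t_0=\lambda_{n,d}$.

Apply Theorem \ref{thm:main} to the segment $t_0\le t\le t_0+1$. For large
$r$ it shows that $L_{t_0}$ is a limit of ample classes and is not big. As
$H$ is nef and big, $L_t$ is nef for $t\ge t_0$ and is not pseudoeffective
for $t<t_0$. Multiplying by $r^{1/d}$ gives the statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wald}]
The Waldschmidt constant is $\inf_m\alpha(I^{(m)})/m$, where $\alpha$ is the
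least degree of a nonzero element. The ideal $I^{(m)}$ is spanned by the
multihomogeneous forms with multiplicity at least $m$ along all the flats.
For rational $t>\lambda_{n,d}r^{1/d}$ the class $tH-E$ is big, and this gives
the upper bound.

Conversely, suppose $I^{(m)}$ contains a nonzero form of multidegree
$(e_1,\dots,e_n)$. The flats are very general, so the same holds for every
permutation of this multidegree. The product of these $n!$ forms has degree
$(n-1)!\sum e_i$ on each factor, and multiplicity at least $n!\,m$ along the
flats. Corollary \ref{cor:nagata} gives
$\sum e_i\ge nm\lambda_{n,d}r^{1/d}$.
\end{proof}

Here are some values of the constant.
\begin{itemize}
\item Points, $d=n$: $\lambda_{n,n}=(n!)^{-1/n}$. This is the case covered by
\cite{OAI2,OAI3}.
\item Lines, $d=n-1\ge2$: $\lambda_{n,n-1}=\big(n/(n-1)!\big)^{1/(n-1)}$.
\item Codimension two: $h_{n,2}$ is the monic Hermite polynomial for the
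weight $e^{-t^2}$, so $\lambda_{n,2}$ is its largest zero.
\item Threefolds in a sixfold: $h_{6,3}=t^6-\frac{10}3t^3+\frac5{18}$, so
$\lambda_{6,3}^3=\frac53+\sqrt{\frac52}$. The constant term comes from the
points where two flats meet.
\end{itemize}

\end{document}
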